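# Chromatic Number in Time $2^{n-n^{1/2-o(1)}}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Since 2006, the best bound for computing the chromatic number of an arbitrary $n$-vertex graph has been $2^n$ times a polynomial. We give a randomized algorithm with running time $2^{n-n^{1/2-o(1)}}$. We also decide $q$-colorability in time $2^{(1-q^{-1-o(1)})n}n^{O(1)}$, uniformly in $q$.

## 1. Introduction

Björklund [1] studied when graph coloring can be done faster than by visiting all states of the natural dynamic program. He beat that program over path decompositions of bounded-degree graphs with few colorings. Jansen and Nederlof [2] removed the assumption on the number of colorings.

For arbitrary graphs the natural states are the $2^n$ vertex subsets. The best known bound is $2^n n^{O(1)}$, due to Björklund, Husfeldt and Koivisto [3]. Faster algorithms are known for sparse graphs [4] and at two extremes.

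* **Few colors.** Zamir [5] obtained $(2-c)^n$ for five and six colors. Pratt [6], and independently Zamir, obtained $(2-c_q)^n$ for every fixed $q$. The refutations of the Exponential Time Hypothesis [7, 8] give $2^{o(n)}$ when $q$ is fixed or grows very slowly.
* **Very small color classes.** Nederlof [9] obtained an exponential saving when the number of colors is linear in $n$. The Set Cover algorithms of Koana, Kumabe and Nederlof [10] and of Chen, Mao and Zhang [11] give one for small independence number, the latter up to $0.0169\log_2 n$.

The $(2-c)^n$ algorithm of [12] assumes the asymptotic rank conjecture, to which counterexamples have since been reported (see [11, §1.3]). Superpolynomial savings over $2^n$ are known for the permanent [13]. To our knowledge, none was known for the chromatic number of general graphs.

**Theorem 1.** For every $\varepsilon>0$, the chromatic number of an $n$-vertex graph can be computed by a randomized algorithm in time $O(2^{\,n-n^{1/2-\varepsilon}})$.

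**Theorem 2.** For every $\varepsilon>0$ there is $c>0$ such that $q$-colorability, with $q$ part of the input, can be decided by a randomized algorithm in time $2^{(1-c/q^{1+\varepsilon})n}n^{O(1)}$.

Both algorithms use exponential space, succeed with probability at least $1/2$, and never underestimate the chromatic number. The recent SAT algorithm [7, 8] is used once, as a black box, for a bounded number of colors. We do not obtain a running time of $(2-c)^n$; that remains open.

**Overview.** We look for a union $X$ of color classes such that $X$ and its complement both lie in small downward-closed families. Suppose the classes have size about $n/k$. There are three sources of savings.

1. If $k>\sqrt n$, there are enough choices of $X$ to correlate it with a random set.
2. If many vertices have few neighbors outside a small set, they have short color lists. We exploit these by interpolation with shared linear forms, following [7] and its characteristic-two variant in [11]. A new layout, based on the spheres of Behrend [16] and the induced matchings of Alon, Moitra and Sudakov [17], allows lists as long as $k^{1-\varepsilon}$.
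3. Otherwise there is a subgraph of degree about $k$, and some balanced $X$ cuts about $1/2+1/k$ of its edges. Talagrand's inequality turns this into a small downward-closed family. The argument is a monotone relative of the convexity proof of the Hanson–Wright inequality [19].

## 2. Tools and conventions

Let $G=(V,E)$ with $n=|V|$ sufficiently large. Logarithms have base two. Write $\bar X=V\setminus X$, $\chi(X)=\chi(G[X])$ and $a(X)=\sum_{v\in X}a_v$. The *sign vector* of $X$ is $x=2\cdot\mathbf 1_X-\mathbf 1$. The norm $\|\cdot\|$ is Euclidean. A *down-set* is a family closed under taking subsets. An algorithm has *saving* $\sigma$ if it runs in time $2^{n-\sigma}n^{O(1)}$.

We use the following known results.

**(F1) Hoeffding's inequality.** For nonzero $a\ge0$ and $\tau>0$, the down-set $\{X:a(X)\le a(V)/2-\tau\}$ has at most $2^n\exp(-2\tau^2/\|a\|^2)$ members.

**(F2) Trimmed subset convolution** [4]. Let $\mathcal D$ be a listed down-set, and consider the algebra with commuting generators $z_v$ and relations $z_v^2=0$ over a commutative ring. The coefficients of $z^X=\prod_{v\in X}z_v$, $X\in\mathcal D$, in a product of two elements can be computed from the corresponding coefficients of the factors with $|\mathcal D|n^{O(1)}$ ring operations. Taking powers of the independent set polynomial gives $\chi(X)$ for all $X\in\mathcal D$ in time $|\mathcal D|n^{O(1)}$. A down-set with a polynomial-time membership test can be listed within this time.

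**(F3) Talagrand's inequality** [14, Theorem 4.1.1]. Let $\mathcal T$ contain at least half of the subsets of $U$. For uniformly random $X\subseteq U$, the distance from $0$ to $\operatorname{conv}\{\mathbf 1_{X\triangle Y}:Y\in\mathcal T\}$ is at least $t$ with probability at most $2e^{-t^2/4}$.

**(F4) Maximal independent sets** [15]. There are at most $3^{n/3}$ of them, and they can be listed with polynomial delay.

**(F5) Subexponential SAT** [7, 8]. For every fixed clause width, satisfiability of CNF formulas on $N$ variables is decidable in time $2^{o(N)}$ times a polynomial in the input size. Hence $q$-colorability is decidable in time $2^{o(n)}$ for every fixed $q$.

For the analysis, fix an optimal coloring $S_1,S_2,\dots$ with $(|S_1|,|S_2|,\dots)$ lexicographically largest. Then

$$\text{every vertex of }S_j\text{ has a neighbor in }S_i\text{ for each }i<j. \tag{1}$$

A *class* is one of the $S_i$. A *block* is a union of classes.

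Every procedure below outputs an upper bound on $\chi(G)$, and we return the smallest output. A procedure *succeeds* if it outputs $\chi(G)$. To *guess* $b$ bits means to try all $2^b$ values, which lowers the saving by $b$. Runs that violate a stated, checkable size bound are discarded.

Given down-sets $\mathcal D,\mathcal D'$, (F2) computes the minimum of $\chi(X)+\chi(\bar X)$ over $X\in\mathcal D$ with $\bar X\in\mathcal D'$. We call this *splitting*. It succeeds if some block $X$ satisfies both conditions.

**Lemma 3.** Let $p,a\ge0$ be vertex weights. Let $Y$ be a block with $p(Y)>0$ whose classes have $p$-weight at most $\beta$. For $0\le\xi\le p(Y)$ there is a block $Z\subseteq Y$ with
$$\xi\le p(Z)\le\xi+\beta,\qquad a(Z)\le a(Y)\,p(Z)/p(Y).$$

*Proof.* Sort the classes of $Y$ with positive $p$-weight by increasing $a(S)/p(S)$. Take the shortest prefix of $p$-weight at least $\xi$. ∎

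## 3. The scale of the coloring

Fix $0<\varepsilon\le1/10$. Let $\delta\le1/100$ be a small absolute constant, chosen in Lemma 10, and put $\gamma=\delta/100$. Let $k_0$ be a sufficiently large power of two, depending on $\varepsilon$. For a power of two $k$, let $R_k$ be the union of the classes of size at most $n/k$.

Two cases have saving $\Omega(n)$.

**(a) $|R_{k_0}|\le(1/2-\gamma)n$.** Fewer than $k_0$ classes lie outside $R_{k_0}$. Compute $\chi(Z)$ for all $Z$ of size at most $(1/2-\gamma)n$. For each such $Z$ and each $j\le k_0$, test by (F5) whether $\bar Z$ is $j$-colorable, and if so output $\chi(Z)+j$.

**(b) $|S_1|\ge0.49n$.** By (1), $S_1$ is a maximal independent set. Let $\mathcal D$ be the down-set generated by the complements of the maximal independent sets $S$ with $|S|\ge0.49n$. By (F4), at most $3^{n/3}\binom{n}{\le0.02n}\le2^{0.7n}$ members of $\mathcal D$ have size above $0.49n$. Use (F2) and output the least $1+\chi(\bar S)$.

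Assume from now on that neither case holds. The sum of $1/\log^2k$ over the powers of two $k\ge k_0$ is at most $\gamma$. So there is a least power of two $k\ge k_0$ with $|R_k\setminus R_{2k}|\ge n/\log^2k$. Call it the *scale*, and put
$$R=R_k,\qquad C=R_k\setminus R_{2k},\qquad \mu=1/\log^2k.$$
Then $k\le n$ and
$$|R|\ge(1/2-2\gamma)n,\qquad |C|\ge\mu n.$$
The block $C$ consists of at least $\mu k$ and at most $2k$ classes. In particular, $\chi(G)\ge k/\log^2k$.

**Lemma 4.** If $F\subseteq R$ is a block with $|F|\le n/200$, then $\bar F$ can be partitioned into two blocks whose sizes differ by at most $n/k$.

*Proof.* Take classes of $\bar R$ in decreasing order of size until their total reaches $0.01n$ or they run out. Since (b) fails, this splits $\bar R$ into two blocks of size at most $0.495n$. Add the classes of $R\setminus F$ one at a time to the currently smaller side. The side that ends larger has size at least $0.4975n$, so it received a class. Just before receiving its last class it was no larger than the other side. ∎

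**Lemma 5.** Let $P,Q\subseteq R$ be disjoint blocks with $|P|+|Q|\le n/200$ and $\big||P|-|Q|\big|\le n/k$. Suppose that
$$|P\cap U|-|Q\cap U|\ge\tau\ge8n/k.$$
Given $U$ and $\tau$, splitting succeeds with saving $\Omega(\tau^2/n)$.

*Proof.* Apply Lemma 4 to $P\cup Q$, obtaining blocks $Z_-,Z_+$. One of $Z_-\cup Q$ and $Z_+\cup Q$ contains at most $|U|/2-\tau/2$ vertices of $U$. Its size is at least $n/2-n/k$. Add classes of $P$ of total size between $\tau/4$ and $\tau/4+n/k$. The resulting block $X$ satisfies
$$|X\cap U|\le|U|/2-\tau/8,\qquad |\bar X|\le n/2-\tau/8.$$
Now apply (F1). ∎

**Proposition 6.** If $k>\sqrt n$, we can succeed with probability at least $1/2$ and saving $\Omega(\sqrt n)$.

*Proof.* Fix a block $F\subseteq R$ with an even number of classes and $n/400\le|F|\le n/200$. Sort its classes by size and pair consecutive ones. The algorithm picks $a\in\{\pm1\}^V$ uniformly and sets $U=\{v:a_v=1\}$.

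For a pair $S,S'$, Khintchine's inequality gives
$$\mathbb E|a(S)-a(S')|\ge\sqrt{(|S|+|S'|)/2}\ge\frac{|S|+|S'|}{2n^{1/4}}.$$
The sum of $|a(S)-a(S')|$ over all pairs has mean at least $n^{3/4}/800$ and variance at most $n$. With probability $1-o(1)$ it is at least $n^{3/4}/1000$.

From each pair, put a class of larger $a$-weight into $P$ and the other into $Q$. By telescoping, $\big||P|-|Q|\big|\le n/k<\sqrt n$. Hence $|P\cap U|-|Q\cap U|\ge n^{3/4}/4000$, and Lemma 5 applies. ∎

Sections 4–6 prove the complementary statement.

**Proposition 7.** If $k\le\sqrt n$, then given $k$ we can succeed with probability at least $1/2$ and saving $\Omega(nk^{-1-3\varepsilon})$.

*Proof of Theorems 1 and 2.* Run (a), (b), and the procedure for every possible scale. The saving is $\Omega(n^{(1-3\varepsilon)/2})$. To decide $q$-colorability, use only the scales with $k/\log^2k\le q$. These satisfy $k=O(q^{1+\varepsilon})$, so the saving is $\Omega(n/q^{(1+\varepsilon)(1+3\varepsilon)})$. Rescale $\varepsilon$. ∎

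From now on $n\ge k^2$. The notation $o(\cdot)$ refers to $k\to\infty$, uniformly in $n$. Inequalities that hold for large $k$ are ensured by the choice of $k_0$.

## 4. Partitioning with short lists

**Lemma 8.** Let $|I|\le2k$. For each $c\in I\cup\{-,+\}$, let $\mathcal F_c$ be a family of $s_c$-element subsets of $V$, with polynomial-time membership queries. Suppose
$$\sum_cs_c=n,\qquad |s_+-s_-|\le n/k,\qquad s_c\le n/k\quad(c\in I).$$
For $c\in I$, let a set $V_c\subseteq V$ with $|V_c|\le nk^{-\varepsilon/2}$ be given. There is an algorithm with saving $nk^{-o(1)}$ such that:

* it accepts only if $V$ has a partition into sets $P_c\in\mathcal F_c$;
* it accepts with probability at least $1/2$ if some such partition has $\sum_{c\in I}|P_c\cap V_c|\ge\mu^3n$.

*Proof.* **Layout.** Put
$$r=\lceil\sqrt{\log k}\rceil,\qquad A=\lceil(2kr)^{1/(r-2)}\rceil,\qquad \Lambda=\{\pm1,\dots,\pm A\}^r.$$
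Then $A=k^{o(1)}$ and $|\Lambda|=k^{1+o(1)}$. By pigeonhole, at least $A^r/(rA^2)\ge2k$ points of $\{1,\dots,A\}^r$ have the same norm. Assign distinct such points to the indices $c\in I$, and give every coordinate an independent random sign. The resulting points $u_c$ are distinct and have equal norm. Give each vertex $v$ an independent uniform point $h_v\in\Lambda$.

A *cut* is a triple $j=(i,\alpha,\beta)$, where $1\le i\le r$ and $\alpha,\beta\in(\mathbb Z+\frac12)\cap(-2A,2A)$. There are $J=16A^2r=k^{o(1)}$ cuts. Define sides by $\sigma_j(\pm)=\pm1$ and
$$\sigma_j(c)=\operatorname{sgn}(u_{c,i})\operatorname{sgn}(|u_{c,i}|-\alpha),\qquad
\sigma_j(v)=\operatorname{sgn}(h_{v,i})\operatorname{sgn}(|h_{v,i}|-\beta).$$
Let $\Delta(c,v)$ count the cuts with $\sigma_j(c)\ne\sigma_j(v)$. Since $\sum_\alpha\operatorname{sgn}(a-\alpha)=2a$ for integers $1\le a\le A$, we have
$$\Delta(c,v)=J/2-2\langle u_c,h_v\rangle\ge1\qquad(c\in I).$$

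**Groups.** Call $(c,v)$ *special* if $c\in I$ and $v\in V_c$. For each $c$ and each value of $u_c+h_v$, number the corresponding special pairs $1,2,\dots$. A *group* consists of all special pairs with the same sum $u_c+h_v$ and the same number.

Distinct pairs $(c,v),(c',v')$ in a group have $c\ne c'$ and $h_{v'}-h_v=u_c-u_{c'}\ne0$. In particular $v\ne v'$. Since $\|u_c\|=\|u_{c'}\|$,
$$\Delta(c,v')=\Delta(c,v)-\|u_c-u_{c'}\|^2\le\Delta(c,v)-1. \tag{2}$$

Fix a partition $(P_c)$ as in the second item, if there is one. With probability $1-o(1)$ the following hold.

1. For every cut $j$, both $|\sum_v\sigma_j(v)|$ and $|\sum_cs_c\sigma_j(c)|$ are at most $nk^{-1/3}$.
2. There are at most $nk^{-\varepsilon/3}$ groups.
3. $\sum_c\sum_{v\in P_c}\Delta(c,v)\le Jn/2+\mu^3n/2$.

For 1, the sums have mean at most $n/k$ in absolute value and variance at most $n^2/k$. Use Chebyshev's inequality and a union bound over the cuts.

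For 2, the Chernoff bound shows that, simultaneously for all $c\in I$ and $h\in\Lambda$, at most $6nk^{-\varepsilon/2}/|\Lambda|+3\log n$ vertices of $V_c$ have $h_v=h$. There are at most $3^r|\Lambda|$ possible sums. So there are at most $3^r(6nk^{-\varepsilon/2}+3|\Lambda|\log n)\le nk^{-\varepsilon/3}$ groups.

For 3, condition on the $u_c$. The $n$ terms are then independent, lie in $[0,J]$, and have mean $J/2$. Chebyshev's inequality applies.

Reject if 1 or 2 fails. Define the *length* of $(c,v)$ to be $\Delta(c,v)-1$ if the pair is special and $\Delta(c,v)$ otherwise. The length of $P\in\mathcal F_c$ is the sum of the lengths of the pairs $(c,v)$ with $v\in P$. Guess the length $b_c$ of each $P_c$, using $O(k\log n)$ bits, and keep only the members of $\mathcal F_c$ with that length. By 3 we may require
$$\sum_cb_c\le J(1/2-\eta)n,\qquad \eta=\frac{\mu^3}{2J}=k^{-o(1)}.$$

**The polynomial.** Take a field $\mathbb F$ of characteristic two and polynomial size, with more than $J+8(2k+2)$ elements. Choose distinct nonzero $\theta_j\in\mathbb F$, one per cut. Work in $\mathbb F[T][z_v:v\in V]/(z_v^2)$. Put
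$$\pi_{c,v}(T)=\prod_{j:\sigma_j(c)\ne\sigma_j(v)}(1-T/\theta_j).$$
For a group $\Gamma$, let $\zeta_\Gamma$ be the sum of $z_v$ over its vertices. In characteristic two, $\zeta_\Gamma^2=0$. Define
$$L_{c,v}=\begin{cases}
\pi_{c,v}z_v,&(c,v)\text{ not special},\\[2pt]
\zeta_\Gamma-\displaystyle\sum_{(c',v')\in\Gamma,\ v'\ne v}\pi_{c,v'}z_{v'},&(c,v)\in\Gamma.
\end{cases}$$
At $T=0$ we have $L_{c,v}=z_v$. By (2), the degree of $L_{c,v}$ in $T$ is at most the length of $(c,v)$.

Choose independent uniform $\omega_{c,P}\in\mathbb F$, sampling and storing each when first needed. Set
$$f_c=\sum_{P\in\mathcal F_c}\omega_{c,P}\prod_{v\in P}L_{c,v},\qquad
\Phi(T)=[z^V]\prod_cf_c.$$
As a polynomial in the $\omega$'s, $\Phi(0)$ has one distinct monomial for each partition and degree at most $2k+2$. We accept if $\Phi(0)\ne0$. By the Schwartz–Zippel lemma, this has both required properties.

**Evaluation.** Put $e=\lfloor(1/2-\eta)n\rfloor$. Since $\deg\Phi<J(e+1)$, it suffices to compute $\Phi$ modulo $(T-\theta_j)^{e+1}$ for every cut $j$.

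Fix $j$. Let $W_\pm=\{v:\sigma_j(v)=\pm1\}$, and let $F_\pm$ be the product of the $f_c$ with $\sigma_j(c)=\pm1$. Then
$$\Phi=\sum_X[z^X]F_-\cdot[z^{\bar X}]F_+. \tag{3}$$
Consider a nonzero term, and put $i_+=|X\cap W_+|$ and $i_-=|\bar X\cap W_-|$. As $F_-$ is homogeneous in the $z_v$, property 1 gives
$$|i_+-i_-|=\big||X|-|W_-|\big|\le nk^{-1/3}.$$

Expand $F_-$ while keeping the forms $\zeta_\Gamma$ intact. A nonzero product uses each $\zeta_\Gamma$ at most once, so these forms supply at most $nk^{-\varepsilon/3}$ variables of a monomial. Every other variable from $W_+$ comes with a factor $T-\theta_j$. The same holds for $F_+$ and $W_-$. The term therefore vanishes modulo $(T-\theta_j)^{e+1}$ unless
$$i_++i_-\le e+2nk^{-\varepsilon/3}.$$
Since $\eta=k^{-o(1)}$, property 1 shows that every surviving term satisfies
$$|X\cap W_+|\le|W_+|/2-\eta n/3,\qquad
|\bar X\cap W_-|\le|W_-|/2-\eta n/3.$$

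By (F1), these conditions define two down-sets of size $2^{n-\Omega(\eta^2n)}$. For $c\in I$, we can expand $f_c$ in time $\binom{n}{\le n/k}^2n^{O(1)}\le2^{n/2}n^{O(1)}$. Each coefficient of $f_\pm$ takes polynomial time, since these factors have no special pairs. So (F2) computes $F_-$ and $F_+$ on the two down-sets, and (3) gives the required residue. The guessing cost $O(k\log n)$ is $o(\eta^2n)$. ∎

## 5. Quadratic forms and small down-sets

Let $U\subseteq V$. Let $M$ be a symmetric matrix indexed by $U$, with entries in $\{0,1,2\}$, zero diagonal, and row sums at most $2k$. Its operator norm is at most $2k$, and each row has squared norm at most $4k$. Put $\lambda=\lceil\sqrt k\log k\rceil$.

Call $Y\subseteq U$, with sign vector $y\in\{\pm1\}^U$, *typical* if
$$|\langle\mathbf 1,y\rangle|\le3\sqrt n,\qquad
|y^TMy|\le9\sqrt{nk},\qquad
\sum_{u\in U}(|(My)_u|-\lambda)_+\le n/k.$$
For uniform $Y$, Chebyshev's inequality bounds the failure probabilities of the first two conditions by $1/9$ and $8/81$. By Hoeffding's inequality, each summand in the third has mean at most $4k\exp(-\lambda^2/(8k))\le1/(4k)$. So the third fails with probability at most $1/4$.

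Hence at least half of all sets are typical. Typicality is preserved by complementation in $U$. For typical $y$ and any $z$ with $\|z\|_\infty\le2$,
$$|\langle z,My\rangle|\le\lambda\|z\|_1+2n/k. \tag{4}$$

For $X\subseteq V$, define
$$\rho_M(X)=\operatorname{dist}\big(0,\operatorname{conv}\{\mathbf 1_{Y\setminus X}:Y\text{ typical}\}\big).$$
This quantity does not increase when $X$ grows, and it is at most the distance in (F3) for $X\cap U$. Therefore
$$\{X:\rho_M(X)\ge t\}\text{ is a down-set of size at most }2^{n+1}e^{-t^2/4}. \tag{5}$$

**Lemma 9.** Suppose $\tau\ge1$ and $\rho_M(X),\rho_M(\bar X)\le\tau$. The sign vector $x$ of $X$, restricted to $U$, satisfies
$$x^TMx\ge-O(\lambda\tau\sqrt n+k\tau^2+n/k),\qquad
|\mathbf 1^TMx|=O(\lambda n+k\tau\sqrt n).$$

*Proof.* By the definition and closure under complementation, there are random typical sets $Y,Y'$ such that
$$e=\mathbb E\mathbf 1_{Y\setminus X},\qquad e'=\mathbb E\mathbf 1_{(X\cap U)\setminus Y'}$$
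have norm at most $\tau$. Their $\ell_1$-norms are then at most $\tau\sqrt n$. Put $f=\mathbb E\mathbf 1_{(X\cap U)\setminus Y}$ and $z=x-\mathbb Ey=2f-2e$. Coordinatewise,
$$\mathbb Ey-2e\le x\le\mathbb Ey'+2e'. \tag{6}$$
Multiplying (6) by the nonnegative vector $\mathbf 1^TM$ and using (4) proves the second bound.

By (6), $2f\le\mathbb Ey'-\mathbb Ey+2e+2e'$. Hence $\|f\|_1\le5\tau\sqrt n$, and
$$\|z\|_1\le\mathbb E\|x-y\|_1\le12\tau\sqrt n.$$
Write $K=\lambda\tau\sqrt n+n/k$. By typicality and (4),
$$x^TMx=\mathbb E[y^TMy]+\mathbb E\langle x-y,My\rangle+\langle z,M\mathbb Ey\rangle+z^TMz
=z^TMz+O(K).$$
Since $M$ and $f$ are nonnegative,
$$0\le4f^TMf=z^TMz+4\langle e,Mz\rangle+4e^TMe.$$
Here $e^TMe\le2k\tau^2$. Using (6), nonnegativity and (4),
$$\langle e,Mz\rangle\le\langle e,M(\mathbb Ey'-\mathbb Ey+2e')\rangle\le O(K)+4k\tau^2.$$
The first bound follows. ∎

## 6. Proof of Proposition 7

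Put $d=\lceil k^{1-\varepsilon}\rceil$. Build a digraph by processing the vertices in a fixed order. If $v$ has at least $d$ neighbors in $G$ whose current in-degree is below $k$, add arcs from $v$ to $d$ of them and put $v$ into a set $B$.

Let $H$ be the final set of vertices of in-degree $k$. Then $|H|\le nd/k\le2nk^{-\varepsilon}$, and
$$\text{each }v\notin B\text{ has fewer than }d\text{ neighbors outside }H. \tag{7}$$

We run one procedure for each of five cases. In each case we assume that the earlier ones do not hold.

### Case 1: $|C\setminus B|\ge\mu^2n$

Number the classes of $C$ in their original order. Guess how many there are. For each vertex of $H$, guess its class number, or that it lies outside $C$. This takes $O(nk^{-\varepsilon}\log k)$ bits.

For $v\notin B$, let its *list* consist of the first $d$ numbers that do not occur on $N(v)\cap H$, or all of them if there are fewer. By (1) and (7), the list of every $v\in C\setminus B$ contains its own class number.

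Let $V_c$ be the set of vertices whose lists contain $c$. At most $dk^{\varepsilon/2}$ numbers have $|V_c|>nk^{-\varepsilon/2}$. Their classes contain at most $2nk^{-\varepsilon/2}$ vertices, so the other classes of $C$ contain at least $\mu^2n/2$ vertices outside $B$.

Among these other classes there is a block $F$ with
$$|F|\le n/200,\qquad |F\setminus B|\ge\mu^3n.$$
Indeed, take all of them if they fit. Otherwise apply Lemma 3 with $p=\mathbf 1$, $a=\mathbf 1_B$ and $\xi=n/400$.

Lemma 4 splits $\bar F$ into blocks $Z_\pm$, each of size at most $(1/2-\mu^3/3)n$. With $O(k\log n)$ bits, guess the set $I$ of class numbers in $F$, the sizes of these classes, the sizes of $Z_\pm$, and the numbers $q_\pm$ of classes in $Z_\pm$.

For $c\in I$, let $\mathcal F_c$ consist of the independent sets of the guessed size. Let $\mathcal F_\pm$ consist of the $q_\pm$-colorable sets of size $|Z_\pm|$. By (F1) and (F2), these two families can be tabulated with saving $\Omega(\mu^6n)$. Run Lemma 8, and output $|I|+q_-+q_+$ if it accepts. After all guesses, the saving is $nk^{-o(1)}$.

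### Case 2: $|R\setminus B|\ge\gamma n$

Choose a block $Q\subseteq C$ with $\mu n/2\le|Q|\le\mu n/2+n/k$. Then $|Q\setminus B|<\mu^2n$. Lemma 3, with $p=\mathbf 1$ and $a=\mathbf 1_B$, gives a block $P\subseteq R\setminus Q$ with
$$|Q|\le|P|\le|Q|+n/k,\qquad |P\setminus B|\ge(\gamma-\mu^2)|P|.$$
Lemma 5 applies with $U=\bar B$ and $\tau=\gamma\mu n/4$. The saving is $\Omega(\mu^2n)$.

### Notation for the remaining cases

Now $|R\cap B|\ge(1/2-3\gamma)n\ge0.49n$. Let $m=d|B|=\Theta(nk^{1-\varepsilon})$ be the number of arcs. Let $p$ and $\ell$ be the distributions of the tail and the head of a uniformly random arc. Thus $p$ is uniform on $B$, and
$$p(R)\ge0.49,\qquad \|p\|^2\le3/n,\qquad \|\ell\|^2\le k/m=O(k^\varepsilon/n).$$
Every class in $R$ has $p$-weight at most $3/k$.

### Case 3: some class $S$ has $p(S)\ge\delta$

Here $|S|\ge\delta n/3\ge33\gamma n$, so $S$ is disjoint from $R$.

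We choose $T\subseteq S$ greedily, and let $U$ be its set of out-neighbors. While $|U|<\delta m/(2k)$, fewer than half of the arcs leaving $S$ end in $U$. So some vertex of $S\cap B$ has at least $d/2$ out-neighbors outside $U$, and we add it to $T$. We stop with
$$|U|\ge\delta m/(2k)=\Omega(nk^{-\varepsilon}),\qquad |T|\le n/k,\qquad U\cap S=\emptyset.$$
Guessing $T$ takes $O(n\log k/k)$ bits.

Take a block $Y\subseteq R$ with $(1/2-3\gamma)n\le|Y|\le(1/2-2\gamma)n$. If $|Y\cap U|\ge(1/2+\gamma)|U|$, put $X=\bar Y$. Otherwise Lemma 3 gives a block $Z\subseteq Y$ with $(1/2-21\gamma)n\le|Z|\le(1/2-20\gamma)n$ and
$$|Z\cap U|\le(1/2+\gamma)\frac{1/2-20\gamma}{1/2-3\gamma}|U|\le(1/2-\gamma)|U|,$$
and we put $X=Z\cup S$.

In both cases $|X\cap U|\le(1/2-\gamma)|U|$ and $|\bar X|\le(1/2-\gamma)n$. Splitting has saving $\Omega(nk^{-\varepsilon})$, including the cost of the guess.

### Case 4: $\sum_i p(S_i)\ell(S_i)\le\mu^2/k$

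Let $W$ be the union of the classes of $p$-weight at least $1/(8k)$. Then $\ell(W)\le8\mu^2$.

A class of $C$ outside $W$ has more than $n/(2k)$ vertices, of which fewer than $n/(8k)$ lie in $B$. Since Case 1 fails, $|C\setminus W|\le\frac43\mu^2n$. Hence $p(W)\ge\mu-3\mu^2\ge\mu/2$.

If $p(W)\ge1/2+\mu^2$, put $X=W$. Otherwise apply Lemma 3 to $\bar W$, with $a=\ell$ and $\xi=1/2+\mu^2-p(W)$. It gives a block $Z$ with
$$\ell(Z)\le\frac{1/2+2\mu^2-p(W)}{1-p(W)}\le\frac12-\frac\mu4+2\mu^2,$$
and we put $X=W\cup Z$.

In both cases $\ell(X)\le1/2-\mu^2$ and $p(\bar X)\le1/2-\mu^2$. Splitting has saving $\Omega(\mu^4nk^{-\varepsilon})$.

### Case 5: none of the above

Let $M$ be the adjacency matrix of the digraph plus its transpose. Define the quadratic form
$$g(u)=\langle p,u\rangle\langle\ell,u\rangle-\frac{u^TMu}{2m}.$$
This is minus the covariance of $u$ at the two ends of a random arc, so adding a constant vector to $u$ does not change it. Write $g(X)=g(\mathbf 1_X)$. Then $g(X)=g(\bar X)=g(x)/4$.

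Classes are independent, so $g(S_i)=p(S_i)\ell(S_i)\ge0$. We record two consequences. First, suppose a random block $X$ contains each $S_i$ independently with probability $\pi_i$, and let $\pi=\sum_i\pi_i\mathbf 1_{S_i}$. Then
$$\mathbb Eg(X)=g(\pi)+\sum_i\pi_i(1-\pi_i)g(S_i)\ge g(\pi). \tag{8}$$
Second, for every block $X$,
$$\sum_{S_i\subseteq X}\big(g(X)-g(X\setminus S_i)\big)
=2g(X)-\sum_{S_i\subseteq X}g(S_i)\le2g(X). \tag{9}$$

**Lemma 10.** If the absolute constant $\delta$ is small enough, there is a block $X$ with
$$|p(X)-1/2|\le3/k,\qquad
p(X\cap R),\,p(\bar X\cap R)\ge0.18,\qquad
g(X)\ge\frac{\mu^2}{1600k}.$$

*Proof.* Let $X^*$ maximize $g$ over blocks, and put $g^*=g(X^*)$. By (8) with all $\pi_i=1/2$, and since Case 4 fails, $g^*\ge\mu^2/(4k)$. Define
$$\theta(X)=|p(X)-1/2|,\qquad \nu(X)=\min\{p(X\cap R),p(\bar X\cap R)\},$$
$$\Psi(X)=200\sqrt{\theta(X)}+100\,(0.19-\nu(X))_+.$$

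Draw a random block $X_0$ using
$$\pi=\tfrac12\mathbf 1+\tfrac1{10}\big(\mathbf 1_{X^*}-p(X^*)\mathbf 1\big),$$
whose entries lie in $[0.4,0.6]$. By (8), $\mathbb Eg(X_0)\ge g^*/100$. Since $g(X_0)\le g^*$, we have $g(X_0)\ge g^*/200$ with probability at least $1/200$.

The variable $p(X_0)$ has mean $1/2$. The variables $p(X_0\cap R)$ and $p(\bar X_0\cap R)$ have means at least $0.196$. Since Case 3 fails, all three have variance at most $\delta/4$. For small enough $\delta$, Chebyshev's inequality gives $\Psi(X_0)\le1/400$ with probability greater than $199/200$.

Thus a block $X$ maximizing $g(X)-g^*\Psi(X)$ has value at least $g^*/400$. It follows that $g(X)\ge g^*/400$ and $\Psi(X)<1$. In particular, $\nu(X)>0.18$ and $\sqrt\theta<1/200$, where $\theta=\theta(X)$.

Suppose $\theta>3/k$. By symmetry, assume $p(X)=1/2+\theta\le0.51$. Maximality and (9) give
$$\sum_{S_i\subseteq X}\big(\Psi(X)-\Psi(X\setminus S_i)\big)\le2. \tag{10}$$
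On the other hand,
$$\sqrt\theta-\sqrt{|\theta-s|}\ge
\begin{cases}s/(2\sqrt\theta),&0\le s\le\theta,\\-s/(4\sqrt\theta),&s\ge0.\end{cases}$$
The first inequality is concavity. The second needs checking only for $s=\theta(1+a^2)$ with $a\ge0$, where it reads $a^2-4a+5\ge0$.

Apply the first inequality to the classes in $R$ and the second to the other classes. Removing $S_i$ changes $\nu$ by at most $p(S_i)$. So the left side of (10) is at least
$$\frac{50}{\sqrt\theta}\big(3p(X\cap R)-p(X)\big)-100
\ge10^4(0.54-0.51)-100=200,$$
a contradiction. ∎

Fix this block $X$, and put $t=\lceil\sqrt{nk^{-1-3\varepsilon}}\rceil$.

Partition $V$ into a large constant number of nearly equal parts. Write $M$ as a sum of constantly many matrices $M'$, one for each unordered pair of possibly equal parts, containing the entries between those parts. Each $M'$, viewed on the union $U$ of its two parts, satisfies the assumptions of Section 5.

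The value $\rho_{M'}(Z)^2$ depends only on $Z\cap U$. It is the optimum of a convex quadratic program of size $2^{O(|U|)}$, and such programs can be solved exactly in polynomial time [18]. With sufficiently many parts, we can therefore tabulate every $\rho_{M'}$ in time $2^{n/2}n^{O(1)}$.

We claim that some $M'$ satisfies
$$\max\{\rho_{M'}(X),\rho_{M'}(\bar X)\}>100t.$$
Otherwise, summing Lemma 9 over all $M'$ gives
$$x^TMx\ge-O(nk^{-3\varepsilon/2}\log k),\qquad
|\mathbf 1^TMx|=O(n\sqrt k\log k).$$
We have $\mathbf 1^TMx=m\langle p+\ell,x\rangle$ and $|\langle p,x\rangle|\le6/k$. As $\varepsilon\le1/10$, it follows that $|\langle\ell,x\rangle|=O(k^{-1/3})$. Hence
$$4g(X)=\langle p,x\rangle\langle\ell,x\rangle-\frac{x^TMx}{2m}
\le O(k^{-4/3})+O(k^{-1-\varepsilon/2}\log k)=o(\mu^2/k).$$
This contradicts Lemma 10 and proves the claim.

By symmetry, assume $\rho_{M'}(X)>100t$. Let $w\ge0$ be the unit vector pointing to the nearest point of the convex hull that defines $\rho_{M'}(X)$, extended by zero to $V$. Then $w(Y\setminus X)>100t$ for every typical $Y$, and $w(V)\le\sqrt n$.

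Apply Lemma 3 to $\bar X\cap R$, with $a=w$ and $\xi=4t/\sqrt n$. Since $1/k\le t/\sqrt n$, we obtain a block $Z$ with
$$4t/\sqrt n\le p(Z)\le7t/\sqrt n,\qquad w(Z)\le7t/0.18<39t.$$
The block $X'=X\cup Z$ has $w(Y\setminus X')>61t$ for every typical $Y$. Consequently,
$$\rho_{M'}(X')\ge t,\qquad p(\overline{X'})\le1/2-t/\sqrt n.$$
By (5) and (F1), these conditions define down-sets of size $2^{n-\Omega(t^2)}$. Both can be listed, the first from the table of $\rho_{M'}$. Splitting for each $M'$ succeeds with saving $\Omega(t^2)=\Omega(nk^{-1-3\varepsilon})$.

Cases 1–4 have larger savings. This proves Proposition 7, and with it Theorems 1 and 2. ∎

## References

1. A. Björklund. Coloring graphs having few colorings over path decompositions. SWAT 2016.
2. B. M. P. Jansen, J. Nederlof. Computing the chromatic number using graph decompositions via matrix rank. *Theoret. Comput. Sci.* 795 (2019). arXiv:1806.10501.
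3. A. Björklund, T. Husfeldt, M. Koivisto. Set partitioning via inclusion–exclusion. *SIAM J. Comput.* 39 (2009). Preliminary versions in FOCS 2006.
4. A. Björklund, T. Husfeldt, P. Kaski, M. Koivisto. Trimmed Moebius inversion and graphs of bounded degree. STACS 2008. See also: Fourier meets Möbius: fast subset convolution. STOC 2007.
5. O. Zamir. Breaking the $2^n$ barrier for 5-coloring and 6-coloring. arXiv:2007.10790.
6. K. Pratt. Breaking the $2^n$ barrier for graph $k$-coloring. arXiv:2607.27159. Zamir's concurrent work is cited there.
7. OpenAI. The Exponential Time Hypothesis is false. Preprint, October 2026.
8. Claude (Anthropic). A $2^{o(n)}$ time algorithm for 3-SAT. Preprint hexagon:2610.00577, October 2026.
9. J. Nederlof. Finding large set covers faster via the representation method. ESA 2016.
10. T. Koana, S. Kumabe, J. Nederlof. Subexponential-time algorithms for $k$-Set Cover and Hamiltonicity via containers. arXiv:2612.05927.
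11. L. Chen, Y. Mao, G. Zhang. Refuting the Set Cover Conjecture via decision sparsification. arXiv:2612.05587.
12. A. Björklund, R. Curticapean, T. Husfeldt, P. Kaski, K. Pratt. Fast deterministic chromatic number under the asymptotic rank conjecture. SODA 2025.
13. A. Björklund. Below all subsets for some permutational counting problems. SWAT 2016.
14. M. Talagrand. Concentration of measure and isoperimetric inequalities in product spaces. *Publ. Math. IHÉS* 81 (1995).
15. J. W. Moon, L. Moser. On cliques in graphs. *Israel J. Math.* 3 (1965). S. Tsukiyama, M. Ide, H. Ariyoshi, I. Shirakawa. A new algorithm for generating all the maximal independent sets. *SIAM J. Comput.* 6 (1977).
16. F. A. Behrend. On sets of integers which contain no three terms in arithmetical progression. *Proc. Natl. Acad. Sci. USA* 32 (1946).
17. N. Alon, A. Moitra, B. Sudakov. Nearly complete graphs decomposable into large induced matchings and their applications. STOC 2012.
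18. M. K. Kozlov, S. P. Tarasov, L. G. Khachiyan. The polynomial solvability of convex quadratic programming. *USSR Comput. Math. Math. Phys.* 20 (1980).
19. R. Adamczak. A note on the Hanson–Wright inequality for random vectors with dependencies. *Electron. Commun. Probab.* 20 (2015).
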